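\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{\bf Global exact controllability to the trajectories of the one-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\'arcena-Petisco, Fern\'andez-Cara and Souza proved that the one-dimensional one-phase Stefan problem is locally exactly controllable to its smooth trajectories. We remove the smallness assumption and the restriction on the dimension. In dimension one, every initial state can be driven to every trajectory in any time. If the boundary temperature of the trajectory stays between two positive constants, this can be done with a nonnegative control, in a time of optimal order. In higher dimensions, local controllability fails around every trajectory. Under the same bounds on the boundary temperature, a state can be driven to the trajectory by a nonnegative control if and only if the two initial enthalpies differ by the Laplacian of a continuous function with bounded support. A local version holds in any time. The proofs rest on a quantitative controllability theorem for the parabolic obstacle problem which needs no smoothness of the controlled interface.
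\end{abstract}

\noindent{\bf Keywords:} Stefan problem, global exact controllability, nonnegative controls, obstacle problem, frequency function.

\smallskip
\noindent{\bf Mathematics Subject Classification:} 35R35, 80A22, 93B05, 93C20

\tableofcontents

\section{Introduction}

The one-phase Stefan problem describes a liquid in contact with a solid kept at the melting temperature. Heat diffuses in the liquid, and the flux arriving at the interface makes the interface move. We ask whether the temperature of a wall can be chosen so as to bring both the liquid and the interface onto a prescribed evolution.

Fix $\beta,\ell_*>0$. Write $Q_\ell=\{(x,t):0<t<T,\ 0<x<\ell(t)\}$, and let $H^{1,2}(Q_\ell)$ consist of the functions with $u,u_x,u_{xx},u_t\in L^2(Q_\ell)$. In one dimension the system is
\begin{equation}\label{stefan}
\left\{\begin{array}{ll}
u_t-u_{xx}=0&\text{in }Q_\ell,\\
u(0,t)=v(t),\quad u(\ell(t),t)=0&\text{in }(0,T),\\
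\beta\ell'(t)=-u_x(\ell(t),t)&\text{in }(0,T),\\
\ell(0)=\ell_0,\quad u(\cdot,0)=u_0.
\end{array}\right.
\end{equation}
Controls belong to $H^{3/4}(0,T)$. Solutions belong to $H^{1,2}(Q_\ell)\times H^1(0,T)$ and satisfy $\ell>\ell_*$. An {\it initial state} is a pair with $\ell_0>\ell_*$, $u_0\in H^1(0,\ell_0)$, $u_0\ge0$ and $u_0(\ell_0)=0$. A {\it trajectory} $(\bar u,\bar\ell,\bar v)$ is a solution issued from an initial state with a control $\bar v\ge0$. The goal is
\begin{equation}\label{goal}
\ell(T)=\bar\ell(T),\qquad u(\cdot,T)=\bar u(\cdot,T).
\end{equation}

B\'arcena-Petisco, Fern\'andez-Cara and Souza \cite[Theorem 1.1]{BFS} achieve \eqref{goal} with $v\ge0$ when the trajectory is smooth, $\bar v>0$, and the initial states are close in $H^1\times\R$. We measure initial states by the potential
\[
w_0(x)=\int_x^\infty(y-x)(u_0(y)+\beta)1_{\{y<\ell_0\}}\,dy,\qquad x\ge0,
\]
and define $\bar w_0$ in the same way.

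\begin{theorem}\label{T1}
Let $(\bar u,\bar\ell,\bar v)$ be a trajectory of \eqref{stefan}.
\begin{enumerate}
\item[(a)] Whatever the time $T>0$ and the initial state, some control achieves \eqref{goal}. It can be taken nonnegative outside an arbitrarily short initial interval.
\item[(b)] Suppose that the trajectory is defined for all $t\ge0$, with $0<v_*\le\bar v\le v^*$. There is $C>0$ such that, for every initial state and every $T\ge C(1+w_0(0))$, some nonnegative control achieves \eqref{goal}.
\item[(c)] If $\bar v\not\equiv0$ on $[0,T]$, there is $\delta>0$ such that some nonnegative control achieves \eqref{goal} whenever $\|w_0-\bar w_0\|_\infty\le\delta$.
\end{enumerate}
\end{theorem}

\begin{rmq}
By \eqref{w} below, \eqref{goal} forces $w_0(0)+\int_0^Tv=\bar w_0(0)+\int_0^T\bar v$. Hence one cannot require $v\ge0$ in (a), the time in (b) has the optimal order as $w_0(0)\to\infty$, and (c) is false if $\bar v\equiv0$. Part (c) contains the theorem of \cite{BFS} and the extensions announced in the remarks that follow it. It also allows data that are far apart in $H^1$.
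\end{rmq}

Now let $d\ge2$. The heater $K\subset\R^d$ is the closure of a bounded open set with smooth boundary $\Gamma$, and the material fills $D=\R^d\setminus K$, which we assume connected. The state is the enthalpy $E$, equal to $u+\beta$ in the liquid and to $0$ in the solid:
\begin{equation}\label{stefand}
E_t=\Delta u,\quad u=(E-\beta)^+\ \text{ in }D\times(0,T),\qquad u=v\ \text{ on }\Gamma,\qquad E(0)=E_0.
\end{equation}
Initial states are nonnegative functions in $L^\infty(D)$ with bounded support, and controls are continuous and nonnegative. Solutions are understood in the usual weak sense, recalled in Section~\ref{obst}.

\begin{theorem}\label{T2}
Let $d\ge2$ and let $(\bar E,\bar v)$ solve \eqref{stefand} for all $t\ge0$, with $0<v_*\le\bar v\le v^*$. For any initial state $E_0$, the following are equivalent:
\begin{enumerate}
\item[(i)] there are $T>0$ and a nonnegative control such that $E(T)=\bar E(T)$;
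\item[(ii)] there is $\zeta\in C(\ol D)$, with bounded support, such that
\begin{equation}\label{pot}
E_0-\bar E_0=\Delta\zeta\quad\text{in }D.
\end{equation}
\end{enumerate}
The implication (i)$\Rightarrow$(ii) holds for every trajectory, without the bounds on $\bar v$.
\end{theorem}

No smallness, smoothness or geometric condition is imposed on the states. For a prescribed time we have a local result. Let $G(t)=K\cup\{x:\int_0^t\bar u(x,s)\,ds>0\}$. We call the trajectory {\it regular} on $[a,b]$, $a<b$, if $\bar v>0$ on $\Gamma\times[a,b]$, $\supp\bar E_0\subset G(a)$, and the sets $G(t)$, $a\le t\le b$, are smooth domains depending smoothly on $t$.

\begin{theorem}\label{T3}
Let $d\ge2$, let $(\bar E,\bar v)$ be regular on some $[a,b]\subset(0,T)$, and let $F\subset G(a)$ be compact. There are $\delta,C>0$ such that, if \eqref{pot} holds with $\zeta\in C(\ol D)$, $\supp\zeta\subset F$ and $\|\zeta\|_\infty\le\delta$, then $E(T)=\bar E(T)$ for some nonnegative control with $\|v-\bar v\|_\infty\le C\|\zeta\|_\infty$.
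\end{theorem}

\begin{rmq}
The literal analogue of \cite[Theorem 1.1]{BFS} is false for every trajectory when $d\ge2$. Take $E_0=\bar E_0+\psi$, where $\psi\ge0$ is smooth, nonzero, arbitrarily small, and supported in a closed ball $B\subset D$. A function $\zeta$ as in (ii) is harmonic in the connected set $D\setminus B$, so it vanishes there. This gives $\int\psi=0$, a contradiction.

On the other hand, (ii) holds whenever $E_0-\bar E_0$ is orthogonal to the homogeneous harmonic polynomials of all large degrees, the origin being inside $K$. Indeed, it suffices to subtract from the Newtonian potential its finite multipole expansion.
\end{rmq}

\begin{rmq}
We do not describe all the states that nonnegative controls can steer in a prescribed time. We also leave open whether the smoothness of $G(t)$ can be dropped from Theorem~\ref{T3}.
\end{rmq}

We now place these results in the literature. Local null controllability of the temperature was proved in \cite{FLM} in one dimension and in \cite{LY} for radial solutions in three dimensions. For two phases, see \cite{AFLS}. Transfers between steady states were constructed by the flatness method in \cite{DPRM,CLT}, and the power series used for Theorem~\ref{T1}(a) comes from those papers. Geshkovski and Maity \cite{GM} proved local null controllability in a periodic strip with surface tension, and raised the question of what happens without it. For heat equations in fixed domains, the waiting time caused by a sign constraint and the strategy of letting the error decay before controlling it appear in \cite{LTZ,PZ}. To our knowledge, \cite{BFS} was so far the best result on controllability to the trajectories of \eqref{stefan}, and none was available for \eqref{stefand}.

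Our approach has three main features.
\begin{itemize}
\item We control the Duvaut transform \cite{Du,FK}, which solves an obstacle problem. Its linearization is the Dirichlet heat equation in the moving domain, with none of the nonlocal terms met in \cite{BFS}. It also reveals \eqref{pot}, a relative of Richardson's conservation laws for Hele-Shaw flows \cite{Ri}.
\item A comparison argument shows that the linearization error is superlinear in the uniform norm. This replaces local inversion. We conclude by a time iteration of the kind that goes back to \cite{LR}; see \cite{Mar} for a survey.
\item For large times, the radius of local controllability is at least a negative power of $T$. When $d\ge2$, the distance to the trajectory decays faster than any such power.
\end{itemize}

Section~\ref{prel} introduces the obstacle problem and states the auxiliary results. Section~\ref{ECT} treats the linearized problem, then the obstacle problem, and then the three theorems. The auxiliary results are proved in Appendices~\ref{A}--\ref{Dapp}.

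\section{Preliminaries}\label{prel}

We write $B_r(x)$ for open balls and $B_r=B_r(0)$. After a translation and a parabolic scaling, $\ol{B_1}$ lies in the interior of $K$. When $d=1$ we take $K=[-2,2]$ and $D=\R\setminus K$. A continuous function $P$ is {\it subcaloric} if $P_t-\Delta P\le0$ in the sense of distributions.

\subsection{Reformulation as an obstacle problem}\label{obst}

Let $J=[a,b]$, and let $f\in L^\infty(D)$ satisfy $f\ge-\beta$, with equality outside a bounded set. We consider
\begin{equation}\label{op}
Y\ge0,\qquad Y_t-\Delta Y\ge f\ \text{ in }D\times(a,b),\qquad Y_t-\Delta Y\le f\ \text{ in }\{Y>0\}.
\end{equation}
A continuous function is a {\it supersolution} if it satisfies the first two conditions, and a {\it subsolution} if it satisfies the third. A {\it solution} satisfies all three, is continuous on $\ol D\times J$ and has bounded support. We use the following standard facts.

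\begin{enumerate}
\item[(O1)] If $Y_1$ is a subsolution and $Y_2$ a supersolution in some region, then $(Y_1-Y_2)^+$ is subcaloric there, because $Y_1>0$ wherever $Y_1>Y_2$. In particular, $|Y_1-Y_2|$ is subcaloric for two solutions.
\item[(O2)] Continuous nonnegative data on $(\ol D\times\{a\})\cup(\Gamma\times J)$, with bounded support, determine a unique solution. It is locally in $W^{2,1}_p$ for all $p<\infty$. For smooth data in bounded domains, see \cite[Chapter 1]{Fr}. Continuous data follow by (O1), and the barriers $\frac\beta2((R-x\cdot\nu)^+)^2$, $|\nu|=1$, confine the support. Solutions on adjacent time intervals can be concatenated.
\item[(O3)] Let $\kappa=\beta/(2d+1)$. If $f=-\beta$ in $B_r(x)\subset D$ and a solution satisfies $Y\le\kappa r^2$ in $B_r(x)\times[t-r^2,t]$, then $Y(x,t)=0$. To see this, compare with $\kappa(|x'-x|^2+t-t')$.
\end{enumerate}

The weak solution of \eqref{stefand} is defined through $U=\int_0^tu$, see \cite{Du,FK}. Namely, $U$ solves \eqref{op} with $f=E_0-\beta$, $U(0)=0$ and $U=\int_0^tv$ on $\Gamma$, and
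\begin{equation}\label{EU}
E(t)=E_0+\Delta U(t).
\end{equation}
Let $M=\max\{\|E_0\|_\infty,\|v\|_\infty\}$. Comparing $U$ with $Mt$, and then with its time translates, gives
\begin{equation}\label{Ut}
0\le U_t\le M.
\end{equation}
The next fact is immediate from \eqref{op}.
\begin{enumerate}
\item[(O4)] Assume \eqref{pot}, and let both $U$ and $Y=U+\zeta$ be positive on $\supp\zeta\times J$. Then $U$ solves \eqref{op} with $f=E_0-\beta$ if and only if $Y$ solves it with $f=\bar E_0-\beta$.
\end{enumerate}

\subsection{Well-posedness of the one-dimensional system}

\begin{proposition}\label{wp}
For every initial state and every $v\in H^{3/4}(0,T)$ with $v\ge0$ and $v(0)=u_0(0)$, system \eqref{stefan} has a unique solution. With $M=\max\{\|u_0\|_\infty,\|v\|_\infty\}$,
\begin{equation}\label{lip}
0\le u\le M,\qquad 0\le\beta\ell'(t)\le\frac{2M}{\min\{\ell(t),\sqrt t\}}\quad\text{a.e.}
\end{equation}
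If $v$ is constant near $t=0$, then $\ell$ is analytic in some interval $(0,\sigma)$.
\end{proposition}

This is essentially classical, the analyticity being due to Friedman \cite{Fr76}. Appendix~\ref{A} gives a proof in the present spaces.

For such a solution, set $w(x,t)=\int_x^\infty(y-x)(u(y,t)+\beta)1_{\{y<\ell(t)\}}\,dy$. Integration by parts and the Stefan condition give $w_t=u$ for $x<\ell(t)$. Hence
\begin{equation}\label{w}
w_t-w_{xx}=-\beta1_{\{w>0\}},\quad w\ge\frac\beta2\big((\ell-x)^+\big)^2,\quad w(0,t)=w_0(0)+\int_0^tv.
\end{equation}
Thus $w(|x|-2,t)$ solves \eqref{op} with $f=-\beta$. Moreover, $w(\cdot,t)$ determines $\ell(t)$ and $u(\cdot,t)$.

\subsection{Observability estimates in moving domains}

A {\it smooth family} is a family $O(t)=X(O,t)$, $t\in J$, where $O$ is a bounded connected smooth open set, $X$ is smooth, and each $X(\cdot,t)$ is a diffeomorphism of $\ol O$ onto its image.

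\begin{definition}
Open sets $G(t)\supset\ol{B_1}$, $t\in J$, are {\it $(\Lambda,\Theta)$-observable} if every compact subset of $\{(x,t):x\in G(t)\}$ lies in $\{(x,t):x\in O(t)\}$ for some smooth family $O(t)\subset G(t)$ with the following property. Whenever $[s,s+\tau]\subset J$ and $\vp_t+\Delta\vp=0$ in $O(t)$, $\vp=0$ on $\partial O(t)$, for $s<t<s+\tau$, with final datum in $L^2$, one has
\begin{equation}\label{obs}
\|\vp(s)\|_{L^2(O(s))}\le\Lambda e^{\Theta/\tau}\|\vp\|_{L^2(B_1\times(s,s+\tau))}.
\end{equation}
\end{definition}

\begin{lemma}\label{star}
Let $R\ge2$, $|J|\le S$ and $G(t)=\{r\nu:|\nu|=1,\ 0\le r<\rho(\nu,t)\}$, where $\rho$ is continuous and
\[
1<\rho\le R,\qquad 0\le\partial_t\log\rho\le\frac1{4S}.
\]
Then the $G(t)$ are $(R^C,\,CR^2\log^2R)$-observable, where $C$ depends only on $d$ and on an upper bound for $R^2/S$.
\end{lemma}

The proof, in Appendix~\ref{B}, adapts the frequency function method of Poon \cite{Po} and Bardos and Phung \cite{BP}. For fixed geometries, the square of the logarithm appears in the work of Laurent and L\'eautaud \cite{LL}.

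\begin{lemma}\label{carl}
Let $G(t)\supset\ol{B_1}$, $t\in[a,b]$, be a smooth family. After decreasing $b$, it is $(\Lambda,\Theta)$-observable for some $\Lambda$ and $\Theta$.
\end{lemma}

This is the Carleman estimate of Fursikov and Imanuvilov \cite{FI} in a moving domain; see Appendix~\ref{Capp}. It is used only for Theorem~\ref{T3}.

\subsection{The liquid region for large times}

\begin{proposition}\label{geo}
Let $d\ge2$, let $U$ correspond to an initial state and to a control with $0<v_*\le v\le v^*$, and set $G(t)=K\cup\{U(t)>0\}$. Then $U(t)\to\infty$ uniformly on bounded subsets of $\ol D$. Moreover, there are $c,C>0$ such that, for all large $t$:
\begin{enumerate}
\item[(i)] $G(t)=\{r\nu:0\le r<\rho(\nu,t)\}$, where $\rho$ is continuous, $\rho^2\le Ct/\log t$ and $0\le\partial_t\log\rho\le C/t$;
\item[(ii)] $U(x,t)\ge c\min\{1,\dist(x,G(t)^c)\}^2$ in $\ol D$;
\item[(iii)] if $x\notin G(t)$ and $r>0$, then $B_r(x)\setminus G(t)$ contains a ball of radius $r/4$.
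\end{enumerate}
\end{proposition}

The growth rates and the reflection argument behind this result are known, see \cite{Mat,QV}. Appendix~\ref{Dapp} contains a full proof, since our boundary data are not constant and we need the bound on the speed.

\section{Exact controllability to the trajectories}\label{ECT}

In Sections~\ref{slin} and \ref{snl}, constants depend only on $d$, $K$ and $\beta$. We denote by $\|g\|_{C^2}$ the supremum of $|g|+|g_t|+|g_{tt}|$.

\subsection{Controllability of the linearized problem}\label{slin}

The physical control is a time derivative of the boundary value in \eqref{op}, so we need controls that are regular in time. As in \cite{BFS}, we obtain them by acting inside the heater.

\begin{lemma}\label{lin}
Let $\Lambda\ge2$, $\Theta\ge1$, $0<\tau\le\Lambda$ and $\M=\Lambda e^{\Theta/\tau}$. Let $O(t)\subset B_\Lambda$, $0\le t\le2\tau$, be a smooth family that satisfies \eqref{obs} and contains the $1/(2\Lambda)$-neighborhood of $K$. Let $y_0\in C(\ol D)$ vanish on $\Gamma$ and outside $O(0)$.

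Then there is $y\in C(\ol D\times[0,2\tau])$, caloric in $D\cap O(t)$ and zero outside $O(t)$, with $y(0)=y_0$ and $y(2\tau)=0$. Its trace $g$ on $\Gamma$, extended by zero in time, belongs to $C^2(\R;C(\Gamma))$, and $\|g\|_{C^2}\le\M^C\|y_0\|_\infty$.
\end{lemma}

\begin{proof}
Normalize $\|y_0\|_\infty=1$, and note that $2,\Lambda,\tau,1/\tau\le\M$. Let $y^0$ solve the heat equation in $D\cap O(t)$ with initial value $y_0$ and zero boundary values. Then $|y^0|\le1$. By local boundary estimates, its derivatives of order $k$ are bounded by $\M^{C_k}$ for $t\ge\tau/4$ and $\dist(x,\Gamma)\le1/(4\Lambda)$.

Using a cutoff and a fixed smooth extension operator, extend $y^0$ into $K$ for these times, with bounds of the same form. Then $F=y^0_t-\Delta y^0$ is smooth, is supported in $K$, and obeys such bounds too.

Let $\chi(t)$ be a standard cutoff, equal to $1$ for $t\le\tau/2$ and to $0$ for $t\ge3\tau/4$. Put $y=y^0$ until $t=\tau/2$, and continue it by
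\[
y_t-\Delta y=\chi F+h1_{B_1\times(\tau,2\tau)}\ \text{ in }O(t),\qquad y=0\ \text{ on }\partial O(t).
\]
The energy estimate gives $\|y(\tau)\|_{L^2}\le\M^C$. By \eqref{obs} and duality, there is $h$ with $\|h\|_{L^2}\le\M\|y(\tau)\|_{L^2}$ such that $y(2\tau)=0$. Then $\|y(t)\|_{L^2}\le\M^C$ for all $t\ge\tau/4$.

Extend $y$ by zero for $t>2\tau$. Since $\Gamma$ is away from $\ol{B_1}$ and from $\partial O(t)$, interior estimates bound $g$, $g_t$ and $g_{tt}$ by $\M^C$ for $t\ge\tau/3$. Finally, $g=0$ for $t\le\tau/2$.
\end{proof}

\subsection{Controllability of the obstacle problem}\label{snl}

Let $\bar Y$ solve \eqref{op} on $J=[a,b]$ and set $G(t)=K\cup\{\bar Y(t)>0\}$. We assume that, for some $\Lambda\ge\max\{2,b-a\}$ and $\Theta\ge1$:
\begin{enumerate}
\item[(H1)] the sets $G(t)$ are nondecreasing, lie in $B_\Lambda$ and contain the $1/\Lambda$-neighborhood of $K$, and $f=-\beta$ outside $G(a)$;
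\item[(H2)] $\bar Y(x,t)\ge\Lambda^{-1}\min\{1,\dist(x,G(t)^c)\}^2$ in $\ol D\times J$;
\item[(H3)] if $x\notin G(t)$ and $r\le1/\Lambda$, then $B_r(x)\setminus G(t)$ contains a ball of radius $r/4$;
\item[(H4)] the sets $G(t)$ are $(\Lambda,\Theta)$-observable.
\end{enumerate}

\begin{proposition}\label{core}
There is $C_0=C_0(d,K,\beta)$ such that the following holds with
\[
\delta=\big(\Lambda e^{\Theta/(b-a)}\big)^{-C_0}.
\]
Let $Y_a\in C(\ol D)$ be nonnegative, with bounded support and $\ve:=\|Y_a-\bar Y(a)\|_\infty\le\delta$. Then there is a solution $Y$ of \eqref{op} with $Y(a)=Y_a$ and $Y=\bar Y$ near $t=b$. The function $g=(Y-\bar Y)|_\Gamma$ belongs to $C^2(J;C(\Gamma))$ and is independent of $t$ near $a$. Moreover,
\[
\|g\|_{C^2}\le\ve/\delta,\qquad\|Y-\bar Y\|_\infty\le\ve/\delta.
\]
\end{proposition}

The main point is that one application of the linear control improves the error superlinearly.

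\begin{lemma}\label{step}
There are $\alpha\in(0,1)$ and $C_1\ge1$ with the following property. Let $[s,s+3\tau]\subset J$ and $\M=\Lambda e^{\Theta/\tau}$. Let $Y(s)\ge0$ be continuous, have bounded support, equal $\bar Y(s)$ on $\Gamma$, and satisfy $\ve:=\|Y(s)-\bar Y(s)\|_\infty\le\M^{-C_1}$.

Then there is $g\in C^2(\R;C(\Gamma))$, supported in $[s,s+3\tau]$, such that $\bar Y+g>0$ on $\Gamma$ and the solution $Y$ with these boundary values satisfies
\[
\|g\|_{C^2}\le\M^{C_1}\ve,\qquad\|(Y-\bar Y)(s+3\tau)\|_\infty\le\M^{C_1}\ve^{1+\alpha}.
\]
\end{lemma}

\begin{proof}
Assume $\ve>0$, and write $z=Y-\bar Y$ and $s_1=s+\tau$.

\smallskip
{\sc 1. The control.} Take $g=0$ on $[s,s_1]$, so that $|z|\le\ve$ there. By (H4), choose a smooth family $O(t)\subset G(t)$ which satisfies \eqref{obs} and contains $K\cup\{\bar Y(t)\ge\ve\}$. For large $C_1$ we have $\ve\le1/(4\Lambda^3)$, so by (H1) and (H2) it contains the $1/(2\Lambda)$-neighborhood of $K$.

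Let $\psi\in C_c(O(s_1);[0,1])$ equal $1$ on $\{\bar Y(s_1)\ge\ve\}$. Lemma~\ref{lin}, applied on $[s_1,s+3\tau]$ with datum $\psi z(s_1)$, provides $y$ and $g$ with
\[
\|g\|_{C^2}\le m:=\M^C\ve.
\]
For large $C_1$ we have $m<\Lambda^{-3}$, hence $\bar Y+g>0$ on $\Gamma$. Since $|z|$ and $|y|$ are subcaloric in $D$, both are at most $m$.

Where $\bar Y>m$, both $Y$ and $\bar Y$ are positive, so $z-y$ is caloric. In that set, $z-y$ vanishes on $\Gamma$ and at $t=s_1$. The maximum principle gives
\begin{equation}\label{red}
\sup_{t\ge s_1}|z-y|\le\sup\{|z(x,t)|+|y(x,t)|:\ t\ge s_1,\ \bar Y(x,t)\le m\}.
\end{equation}

\smallskip
{\sc 2. The estimate near the interface.} Set $P=2|z|$ for $t<s_1$ and $P=|z|+|y|$ for $t\ge s_1$. Then $0\le P\le2m$. The function $P$ is subcaloric on both time intervals and can only jump down at $s_1$, so it obeys the comparison principle.

Fix $(x,t)$ as on the right of \eqref{red}. By (H2), there is $x_0\notin G(t)$ with $|x-x_0|\le\sqrt{\Lambda m}$. Put
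\[
Q_r=B_r(x_0)\times[t-r^2,t],\quad r_0=\min\Big\{\frac1\Lambda,\frac{\sqrt\tau}2\Big\},\quad r_1=\max\Big\{4\sqrt{\Lambda m},\,8\sqrt{m/\kappa}\Big\}.
\]
Let $r_1\le r\le r_0$. By (H1) and (H3), $B_r(x_0)$ lies in $D$ and contains a ball $B_{r/4}(x_1)$ that misses $G(t')$ for all $t'\le t$. In this ball $f=-\beta$, $\bar Y=y=0$ and $Y\le m\le\kappa(r/8)^2$. By (O3), $P=0$ on $B_{r/8}(x_1)$ at time $t-r^2$.

Consider the Dirichlet heat flow in $B_r(x_0)$ which starts at that time from $1_{B_{r/8}(x_1)}$. By scaling and the positivity of the heat kernel, it is at least $1-4^{-\alpha}$ in $Q_{r/2}$, for some $\alpha=\alpha(d)\in(0,1)$. The function $\sup_{Q_r}P-P$ dominates $\sup_{Q_r}P$ times this flow. Therefore
\[
\sup_{Q_{r/2}}P\le4^{-\alpha}\sup_{Q_r}P.
\]
Since $(x,t)\in Q_{r_1/2}$, iteration gives
\[
P(x,t)\le Cm(r_1/r_0)^{2\alpha}\le\M^C\ve^{1+\alpha}.
\]
The same bound is trivial if $r_1>r_0$. As $y(s+3\tau)=0$, the lemma follows from \eqref{red}.
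\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
On the first quarter of $J$, let $g$ be $(Y_a-\bar Y(a))|_\Gamma$ times a cutoff in time that passes from $1$ to $0$. The boundary values remain positive because $\bar Y\ge\Lambda^{-3}$ on $\Gamma$. On this interval $|Y-\bar Y|\le\ve$ and $\|g\|_{C^2}\le C(1+(b-a)^{-2})\ve$.

Let $q=1+\alpha/2$ and $\tau_k=\tau_0q^{-k}$, where $3\sum_{k\ge0}\tau_k=(b-a)/2$. Set $\M_k=\Lambda e^{\Theta/\tau_k}$ and $\delta_0=\M_0^{-2C_1/\alpha}$. Since $\M_k\le\M_0^{q^k}$, we have $\M_k^{C_1}\le\delta_0^{-\alpha q^k/2}$. Choose $C_0$ so large that $\delta\le\delta_0$ and $C(1+(b-a)^{-2})\le1/\delta$.

Apply Lemma~\ref{step} on consecutive intervals of lengths $3\tau_k$. We claim that the error $\ve_k$ at the start of the $k$-th interval satisfies
\[
\ve_k\le(\ve/\delta_0)\,\delta_0^{q^k}.
\]
This holds for $k=0$. If it holds for $k$, then $\ve_k\le\delta_0^{q^k}\le\M_k^{-C_1}$, so the lemma applies. It gives $\ve_{k+1}\le\delta_0^{\alpha q^k/2}\ve_k$, which proves the claim for $k+1$.

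The $k$-th control has norm at most $(\ve/\delta_0)\delta_0^{(1-\alpha/2)q^k}$, which tends to zero. So the concatenated control, extended by zero to the last quarter of $J$, is of class $C^2$ in time and has norm at most $\ve/\delta$. The corresponding solution is continuous and $\ve_k\to0$, hence it equals $\bar Y$ on the last quarter. The bound on $Y-\bar Y$ follows from (O1).
\end{proof}

\subsection{Controllability of the one-dimensional system}

\begin{proof}[Proof of Theorem~\ref{T1}(c)]
By the continuity of $\bar v$ and \eqref{lip}, there are $J=[a,b]\subset(0,T]$ and $A\ge1$ such that
\begin{equation}\label{A1}
A^{-1}\le\bar\ell\le A,\quad0\le\bar\ell'\le A,\quad\bar v\ge A^{-1}\ \text{ on }J,\qquad b-a=\frac1{2A}.
\end{equation}
The function $\bar Y(x,t)=\bar w(|x|-2,t)$ satisfies (H1)--(H3) by \eqref{w}. It satisfies (H4) by Lemma~\ref{star}, with $\rho=2+\bar\ell$ and $S=b-a$. The constants $\Lambda$ and $\Theta$ depend only on $A$ and $\beta$.

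Let $\|w_0-\bar w_0\|_\infty\le\delta$. On $[0,a]$ take
\begin{equation}\label{v0}
v=\chi\,u_0(0)+(1-\chi)\bar v,
\end{equation}
where the cutoff $\chi$ equals $1$ near $0$, vanishes near $a$, and has support so short that $\int_0^a|v-\bar v|\le\delta$. By \eqref{w} and (O1), $\|w(a)-\bar w(a)\|_\infty\le2\delta$.

If $\delta$ is small, depending only on $A$ and $\beta$, Proposition~\ref{core} gives $Y$ and $g$ with $|g_t|\le1/A$. Take $v=\bar v+g_t(2,\cdot)$ on $J$ and $v=\bar v$ afterwards. Then $v\in H^{3/4}(0,T)$ and $v\ge0$, so Proposition~\ref{wp} provides a solution of \eqref{stefan}. By \eqref{w} and (O1), its potential is $Y(x+2,t)$ on $J$. Hence $w=\bar w$ for $t\ge b$, which gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(b)]
With $M=\sup\bar u<\infty$, we have
\[
\frac\beta2\bar\ell(t)^2\le\bar w(0,t)=\bar w_0(0)+\int_0^t\bar v\le\frac{\beta+M}2\bar\ell(t)^2.
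\]
So for $t\ge1/2$ the quotient $\bar\ell(t)/\sqrt t$ lies between two positive constants, and $\bar\ell'\le C/\sqrt t$ by \eqref{lip}. The equations are invariant under
\[
(u,\ell,w)\mapsto\big(u(\sqrt Tx,Tt),\ T^{-1/2}\ell(Tt),\ T^{-1}w(\sqrt Tx,Tt)\big).
\]
For $T\ge1$, the rescaled trajectories satisfy \eqref{A1} with $b=1$ and a fixed $A$. The preceding proof therefore applies, with a fixed $\delta$, as soon as $\|w_0-\bar w_0\|_\infty\le\delta T$. Finally, $\|w_0-\bar w_0\|_\infty\le w_0(0)+\bar w_0(0)$.
\end{proof}

For part (a) we prescribe the interface and solve for the temperature, following \cite{DPRM,CLT}.

\begin{lemma}\label{flat}
Let $\ell$ be of Gevrey class $3/2$ on a compact interval $I$. There is a smooth solution of $u_t=u_{xx}$ in $\R\times I$ with $u=0$ and $u_x=-\beta\ell'$ on $x=\ell(t)$.
\end{lemma}

\begin{proof}
A formal solution is $u=\sum_na_n(t)(x-\ell(t))^n/n!$, where
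\[
a_0=0,\qquad a_1=-\beta\ell',\qquad a_{n+2}=a_n'-\ell'a_{n+1}.
\]
Let $|\ell^{(j+1)}|\le B(R/2)^j(j!)^{3/2}$, and choose $A\ge1$ with $A^2\ge R+2AB$. Then
\[
|a_n^{(k)}|\le\beta BA^nR^k\big((n+2k)!\big)^{3/4}.
\]
This is clear for $n=0,1$. The induction step follows from the Leibniz rule and
\[
\binom kj(j!)^{3/2}\le\Big(\frac{k!}{(k-j)!}\Big)^{3/2}\le\Big(\frac{(n+1+2k)!}{(n+1+2k-2j)!}\Big)^{3/4}.
\]
Hence the series and all its derivatives converge locally uniformly in $\R\times I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(a)]
Let $(u^1,\ell^1)$ start from $(u_0,\ell_0)$ with the constant control $u_0(0)$. There is also a solution $(u^2,\ell^2)$ which starts from $(\bar u_0,\bar\ell_0)$, satisfies \eqref{goal}, and has a nonnegative control that is constant near $0$. If $\bar v\equiv0$, it is the trajectory itself. Otherwise it is given by the proof of (c), see \eqref{v0}. By Proposition~\ref{wp}, both interfaces are analytic in $(0,5\sigma)$ for all small $\sigma>0$.

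Let $\chi$ be a Gevrey function of class $3/2$ with values in $[0,1]$, equal to $1$ for $t\le2\sigma$ and to $0$ for $t\ge3\sigma$. Put
\[
\ell=\chi\ell^1+(1-\chi)\ell^2>\ell_*,
\]
and let $u$ be given by Lemma~\ref{flat} on $[\sigma,4\sigma]$.

For $\sigma<t<2\sigma$, the difference $u-u^1$ has zero Cauchy data on $x=\ell(t)$. Its extension by zero to $x>\ell(t)$ is caloric, hence analytic in $x$, hence zero. Likewise $u=u^2$ for $3\sigma<t<4\sigma$. So $u^1$, $u$ and $u^2$ glue to a solution of \eqref{stefan} satisfying \eqref{goal}. Its trace at $x=0$ belongs to $H^{3/4}(0,T)$ and is nonnegative outside $[2\sigma,3\sigma]$.
\end{proof}

\subsection{Controllability in higher dimensions}

\begin{proof}[Proof of Theorem~\ref{T2}]
If $E(T)=\bar E(T)$, then \eqref{EU} gives \eqref{pot} with $\zeta=\bar U(T)-U(T)$. Conversely, assume (ii).

\smallskip
{\sc 1. Approaching the trajectory.} Choose $\chi\in C_c(0,\infty)$ with $\int\chi=1$ and $\|\chi\|_\infty\|\zeta\|_\infty\le v_*/2$. Let $U^0$ correspond to $E_0$ and to the control $v^0=\bar v-\chi\zeta\ge v_*/2$. Proposition~\ref{geo} applies to $U^0$ and to $\bar U$. By (O4), for large times $Y^0=U^0+\zeta$ solves the same obstacle problem as $\bar U$, and $Y^0=\bar U$ on $\Gamma$.

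Thus $\ve(t)=\|Y^0(t)-\bar U(t)\|_\infty$ is eventually nonincreasing. For $s\in[t,2t]$, the subcaloric function $|Y^0-\bar U|$ vanishes outside a ball $B_R$ with $R^2\le Ct/\log t$. Comparison in $D\cap B_R$ with $2\ve(t)e^{-(s-t)/R^2}\cos(x_1/R)$ gives $\ve(2t)\le2t^{-1/C}\ve(t)$. Consequently,
\begin{equation}\label{decay}
\ve(t)=O(t^{-n})\quad\text{for every }n.
\end{equation}

\smallskip
{\sc 2. Reaching the trajectory.} Let $J=[a,T]$ with $T-a=S=cT$, where $c>0$ is small and fixed and $T$ is large. By Proposition~\ref{geo}, Lemma~\ref{star} applies to the sets $G(t)$ associated with $\bar U$, with $R^2=CT/\log T\le S$. So $\bar U$ satisfies (H1)--(H4) with
\[
\Lambda=T^C,\qquad\Theta=CT\log T,
\]
where $C$ is independent of $T$. The radius in Proposition~\ref{core} then satisfies $\delta\ge T^{-C'}$.

By \eqref{decay}, that proposition applies to $Y_a=Y^0(a)$ for large $T$, and both $\|g\|_{C^2}$ and $\|Y-\bar U\|_\infty$ tend to zero as $T\to\infty$. In particular, $Y$ and $Y-\zeta$ are positive on $\supp\zeta\times J$. The control equal to $v^0$ on $[0,a]$ and to $\bar v+g_t$ on $J$ is continuous and positive. By (O4), it produces $U=Y-\zeta$ on $J$. Therefore
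\[
E(T)=E_0+\Delta(\bar U(T)-\zeta)=\bar E(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Since $G(t)$ is nondecreasing, we may replace $J=[a,b]$ by a short interval in its interior. Then $\bar U>0$ on $\Gamma\times J$, and (H4) holds by Lemma~\ref{carl}. Conditions (H1) and (H3) hold for large $\Lambda$.

Near $\partial G(t)$, on the liquid side, $\bar U_t-\Delta\bar U=-\beta$ with zero boundary values, so $\bar U$ is smooth up to the interface. There $\nabla\bar U=0$, because the gradient is continuous by (O2). Hence $\bar U_t=0$ and $\partial_n^2\bar U=\beta$ on the interface. By compactness, (H2) holds.

Take $v=\bar v$ on $[0,a]$. For the problem solved by $\bar U$, the function $U+\zeta+\|\zeta\|_\infty$ is a supersolution and $U+\zeta-\|\zeta\|_\infty$ is a subsolution. So $Y_a=U(a)+\zeta$ satisfies $\|Y_a-\bar U(a)\|_\infty\le\|\zeta\|_\infty$. For $t\ge a$, $\bar U$ has a positive lower bound on $F\cap\ol D$. Hence $Y_a\ge0$ if $\|\zeta\|_\infty$ is small.

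Proposition~\ref{core} gives $Y$ and $g$, with $\|g\|_{C^2}$ and $\|Y-\bar U\|_\infty$ at most $C\|\zeta\|_\infty$. Extend $Y$ by $\bar U$ for $t\ge b$, and set $v=\bar v+g_t1_J$. For small $\|\zeta\|_\infty$, we have $v\ge0$, and (O4) gives $U=Y-\zeta$ on $[a,T]$. Thus $E(T)=\bar E(T)$.
\end{proof}

\begin{appendices}

\section{Proof of Proposition~\ref{wp}}\label{A}

As in \cite{BFS}, set $p(y,t)=u(y\ell(t),t)$ and $q=\ell^2$. We insert a parameter $\lambda$, following Angenent \cite{An}, and consider
\begin{gather*}
p_t-\frac{p_{yy}}{q_0}=\Big(\frac\lambda q-\frac1{q_0}\Big)p_{yy}-\frac{\lambda y}{\beta q}\,p_y(1,t)\,p_y,\\
q(t)=q_0-\frac{2\lambda}\beta\int_0^tp_y(1,s)\,ds,
\end{gather*}
with $q_0=\ell_0^2$, $p(0,t)=v(t)$, $p(1,t)=0$ and $p(y,0)=u_0(y\ell_0)$. For $\lambda=1$ this is \eqref{stefan}.

Give $H^{1,2}((0,1)\times(0,\sigma))$ the norm $\|p\|=\|p\|_{H^{1,2}}+\sup_t\|p(t)\|_{H^1}$. The linear problem on the left is solvable with bounds uniform in $\sigma\le T$. From $|p_y(1,t)|^2\le C\|p(t)\|_{H^1}\|p(t)\|_{H^2}$ we get $\|p_y(1,\cdot)\|_{L^2}\le C\sigma^{1/4}\|p\|$. So, on any fixed ball, the right side has norm and Lipschitz constant $O(\sigma^{1/4}+|\lambda-1|)$ as a map into $L^2$.

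The contraction principle gives a unique local solution. In the complexified space, it depends holomorphically on $\lambda$ near $1$. If $v$ is constant on $[0,\sigma]$, uniqueness gives $q_\lambda(t)=q_1(\lambda t)$ for real $\lambda\le1$ close to $1$. Hence $q_1$ is analytic in $(0,\sigma)$.

The maximum principle gives $0\le u\le M$, and therefore $\ell'\ge0$. Fix $t_0$, and set $r=\min\{\ell(t_0),\sqrt{t_0}\}$ and $\xi=(\ell(t_0)-x)/r$. In the part of $Q_\ell$ where $\xi<1$ and $t_0-r^2<t<t_0$, the function
\[
M\big(2\xi-\xi^2+(t_0-t)/r^2\big)
\]
is supercaloric and dominates $u$ on the parabolic boundary. So $u(x,t_0)\le2M\xi$, which proves \eqref{lip}.

Away from $t=0$, the function $p$ now solves the linear equation $qp_t=p_{yy}+\frac12q'yp_y$, where $q\ge q_0$ is Lipschitz. Hence $\|p(t)\|_{H^1}$ stays bounded, and the solution extends to $[0,T]$.\qed

\section{Proof of Lemma~\ref{star}}\label{B}

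Extend $\log\rho$ constantly in time outside $J$, mollify it in $(\nu,t)$, and subtract a small constant. This gives smooth families that exhaust $G(t)$ from inside and satisfy the same hypotheses. So we may assume that $\rho$ is smooth.

Rescale space by $R$ and time by $R^2$, and reverse time. Now $\vp_t=\Delta\vp$ for $0<t<\tau$, with zero boundary values, in domains lying between $B_r$ and $B_1$, where $r=1/R$. In these variables $\partial_t\log\rho\ge-1/(4S)$, $\tau\le S$ and $S\ge1/C$. The $L^2$ norm $\|\vp(t)\|$ is nonincreasing.

\smallskip
{\sc 1. Monotonicity of the frequency.} For $0<\lambda\le S$, put $\vartheta=\tau-t+\lambda\le2S$ and
\[
\mathcal G=\vartheta^{-d/2}e^{-|x|^2/4\vartheta},\qquad H_\lambda=\int\vp^2\mathcal G,\qquad n_\lambda=\frac\vartheta{H_\lambda}\int|\nabla\vp|^2\mathcal G.
\]
In the variables $\xi=x/\sqrt\vartheta$ and $s=-\log\vartheta$, the function $\psi(\xi,s)=\vp(x,t)$ solves $\psi_s=\mathcal L\psi:=\Delta\psi-\frac12\xi\cdot\nabla\psi$. The operator $\mathcal L$ is symmetric for the weight $\gamma=e^{-|\xi|^2/4}$. The new domain has outward normal velocity $V\ge0$, since $\partial_t\log\rho+1/(2\vartheta)\ge0$.

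We have $H_\lambda=\int\psi^2\gamma$ and $I:=n_\lambda H_\lambda=\int|\nabla\psi|^2\gamma$. On the boundary $\psi_s=-V\partial_n\psi$, so
\[
\partial_sH_\lambda=-2I,\qquad\partial_sI=-2\int|\mathcal L\psi|^2\gamma-\int_\partial V|\partial_n\psi|^2\gamma\le-\frac{2I^2}{H_\lambda}.
\]
Therefore
\begin{equation}\label{freq}
n_\lambda\text{ is nonincreasing},\qquad\partial_t\log H_\lambda=-2n_\lambda/\vartheta.
\end{equation}
Integrating by parts with $\xi\gamma=-2\nabla\gamma$ and using Young's inequality also gives
\begin{equation}\label{hardy}
\int|\xi|^2\psi^2\gamma\le(4d+16n_\lambda)H_\lambda.
\end{equation}

\smallskip
{\sc 2. Observation at one time.} Let $N\ge1$ and suppose that $\|\vp(\tau)\|>e^{-N}\|\vp(0)\|$. Set
\[
\mu=1+1/\tau+\sqrt{N/\tau},\qquad h=1/(4\mu)\le\tau/4.
\]
Since $H_S$ is comparable to $S^{-d/2}\|\vp\|^2$, integrating \eqref{freq} over $(0,\tau/2)$ gives $n_S/S\le CN/\tau$ on $[\tau/2,\tau]$. Integrating it over $(\tau-2h,\tau)$ then gives $\|\vp(\tau-2h)\|\le e^{C\mu}\|\vp(\tau)\|$. So, for $\lambda\le h$,
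\[
H_\lambda(\tau-2h)\le(2h)^{-d/2}e^{C\mu}\|\vp(\tau)\|^2,\qquad H_\lambda(\tau-h)\ge(2h)^{-d/2}e^{-\mu}\|\vp(\tau)\|^2.
\]
As $(2h+\lambda)/(h+\lambda)\ge3/2$, \eqref{freq} yields $n_\lambda\le C_2\mu$ on $[\tau-h,\tau]$. Hence
\[
H_\lambda(\tau)\ge(\lambda/2h)^{2C_2\mu}H_\lambda(\tau-h).
\]
Choose $\lambda=r^2/(C_3\mu)$ with $C_3=8d+32C_2$. By \eqref{hardy}, the region $|x|\ge r$ contributes at most half of $H_\lambda(\tau)$. Thus
\[
\|\vp(\tau)\|_{L^2(B_r)}^2\ge\tfrac12\lambda^{d/2}H_\lambda(\tau)\ge\tfrac12(2r^2/C_3)^{2C_2\mu+d/2}e^{-\mu}\|\vp(\tau)\|^2.
\]
Let $L=\log R\ge\log2$. With or without the assumption made on $N$, we have proved
\[
\|\vp(\tau)\|\le e^{CL\mu}\|\vp(\tau)\|_{L^2(B_r)}+e^{-N}\|\vp(0)\|.
\]

\smallskip
{\sc 3. Conclusion.} By Young's inequality, $CL\mu\le N+C'L+C'L^2/\tau$. Let $\mathcal O=\|\vp\|_{L^2(B_r\times(0,\tau))}$. Given $0\le t<t'\le\tau$, choose $t''$ in the second half of $[t,t']$ with $\|\vp(t'')\|^2_{L^2(B_r)}\le2\mathcal O^2/(t'-t)$. Step 2 on $[t,t'']$ gives
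\[
\|\vp(t')\|\le R^{C_4}e^{N+C_4L^2/(t'-t)}\mathcal O+e^{-N}\|\vp(t)\|\qquad\text{for all }N\ge1.
\]
We finish with a telescoping sum, as in \cite{Mi}. Take $t_k=(3/4)^k\tau$ and $N_k=(1+4C_4L^2/\tau)(4/3)^k$. Since $4N_k=3N_{k+1}$,
\[
e^{-3N_k}\|\vp(t_k)\|-e^{-3N_{k+1}}\|\vp(t_{k+1})\|\le R^{C_4}e^{-N_k}\mathcal O.
\]
Summing over $k$ gives $\|\vp(\tau)\|\le R^Ce^{CL^2/\tau}\mathcal O$. In the original variables, this is the assertion.\qed

\section{Proof of Lemma~\ref{carl}}\label{Capp}

By \cite[Lemma 1.1]{FI}, there is a smooth function that is positive in $G(a)$, vanishes on $\partial G(a)$, and has no critical point in $\ol{G(a)}\setminus B_{1/4}$. Transport it by the diffeomorphisms to get $\eta(x,t)$. If $b-a\le1$ is small, then $|\nabla\eta|\ge c>0$ outside $B_{1/2}$.

We prove \eqref{obs} with $O(t)=G(t)$, on an interval translated to $(0,\tau)$. For parameters $s,\lambda\ge1$, set
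\begin{gather*}
\theta=\frac1t+\frac1{\tau-t},\qquad\xi=s\theta e^{\lambda\eta},\qquad\Phi=\xi-s\theta e^{2\lambda\|\eta\|_\infty},\\
\mu=\lambda^2\xi|\nabla\eta|^2,\qquad p=|\nabla\Phi|^2-\Phi_t.
\end{gather*}
Note that $\theta\ge4$, $|\theta'|\le\theta^2$ and $|\theta''|\le2\theta^3$. The function $\psi=e^\Phi\vp$ satisfies $P_1\psi+P_2\psi=(\Delta\Phi-2\mu)\psi$, where
\[
P_1\psi=\Delta\psi+p\psi,\qquad P_2\psi=\psi_t-2\nabla\Phi\cdot\nabla\psi-2\mu\psi.
\]
In particular, $\|P_1\psi\|^2+2(P_1\psi,P_2\psi)\le C_\lambda\iint\xi^2\psi^2$. If $V$ is the normal velocity of $\partial G(t)$, integration by parts gives
\begin{align*}
(P_1\psi,P_2\psi)={}&\iint\Big[2D^2\Phi(\nabla\psi,\nabla\psi)+(2\mu-\Delta\Phi)|\nabla\psi|^2+2\psi\nabla\mu\cdot\nabla\psi\Big]\\
&+\iint\Big[\operatorname{div}(p\nabla\Phi)-2\mu p-\frac{p_t}2\Big]\psi^2+\int_0^\tau\!\!\int_{\partial G(t)}\Big(\lambda\xi|\nabla\eta|-\frac V2\Big)|\partial_n\psi|^2.
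\end{align*}
The first two terms add up to at least $(\lambda^2|\nabla\eta|^2-C\lambda)\xi|\nabla\psi|^2$. The third is at least $-|\nabla\psi|^2-C_\lambda\xi^2\psi^2$. The second bracket is at least $(\lambda^4|\nabla\eta|^4-C\lambda^3)\xi^3-C_\lambda s^2\theta^3$.

Fix $\lambda$ large and then $s$ large, both independent of $\tau$. The boundary term is then nonnegative, and
\[
\|P_1\psi\|^2+\iint(\xi|\nabla\psi|^2+\xi^3\psi^2)\le C\int_0^\tau\!\!\int_{B_{1/2}}(\xi|\nabla\psi|^2+\xi^3\psi^2).
\]
Multiply $\Delta\psi=P_1\psi-p\psi$ by $\chi^2\xi\psi$, where $\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$, and use $|p|\le C\xi^2$. This bounds the local gradient term by a small multiple of the left side plus $C\int_0^\tau\!\int_{B_1}\xi^3\psi^2$. Hence
\[
\iint\xi^3e^{2\Phi}\vp^2\le C\int_0^\tau\!\!\int_{B_1}\xi^3e^{2\Phi}\vp^2.
\]
The weight is at most $C$, and it is at least $e^{-C/\tau}$ for $\tau/3<t<2\tau/3$. Since $\|\vp(t)\|_{L^2}$ is nondecreasing, \eqref{obs} follows.\qed

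\section{Proof of Proposition~\ref{geo}}\label{Dapp}

Let $B_{R_0}$ contain $K\cup\supp E_0$, and let $M$ be as in \eqref{Ut}.

\smallskip
{\sc 1. Radial barriers.} The radial function
\[
\Psi_R(r)=\frac1d\int_{\min\{r,R\}}^R(R^ds^{1-d}-s)\,ds
\]
satisfies $\Delta\Psi_R=1_{B_R}$ away from the origin. If $\beta\Psi_R(R_0)\ge Mt$, then (O1) gives $U(t)\le\beta\Psi_R$ outside $B_{R_0}$. Also, $\Delta U(t)\le M+\beta$ by \eqref{op} and \eqref{Ut}. So if $(M+\beta)\Psi_R(1)\le v_*t$, the elliptic maximum principle in $D\cap B_R$ gives $U(t)\ge(M+\beta)\Psi_R$.

Let $L(t)=t^{1/d}$ if $d\ge3$, and $L(t)=(t/\log t)^{1/2}$ if $d=2$. For large $t$ we obtain
\begin{equation}\label{bar}
U(t)\ge(M+\beta)\Psi_{cL(t)}\ \text{ in }\ol D,\qquad U(t)\le\beta\Psi_{CL(t)}\ \text{ outside }B_{R_0}.
\end{equation}
Hence $G(t)\subset B_{CL(t)}$, and $U(t)\to\infty$ uniformly on bounded sets.

For a large constant $A$, put $r(t)=A$ if $d\ge3$, and $r(t)=t^{1/2-1/A}$ if $d=2$. There are $t_1$ and $c_1\in(0,M]$ such that, for $t\ge t_1$, we have $r(t)>R_0$ and
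\begin{align}
U(x,s)&\le v_*s&&\text{if }|x|\ge r(t),\ 0\le s\le t,\label{up}\\
U(x,t)&\ge c_1t&&\text{if }x\in\ol D,\ |x|\le2r(t).\label{low}
\end{align}
Indeed, \eqref{low} follows from \eqref{bar}. For $d\ge3$, \eqref{up} follows by comparison with $Ms(R_0/|x|)^{d-2}$. For $d=2$, \eqref{bar} gives $U(x,s)\le C's/A$ when $s$ is large and $|x|\ge r(s)$, with $C'$ independent of $A$. For the remaining $s$ the support of $U$ is bounded, while $r(t)\to\infty$.

\smallskip
{\sc 2. Reflection.} Fix $t\ge t_1$, a unit vector $\nu$ and $a\ge r(t)$. Let $x^*$ be the reflection of $x$ in the plane $x\cdot\nu=a$. The function $\widetilde U$, equal to $\min\{U,v_*s\}$ in $D$ and to $v_*s$ in $K$, is continuous. Consider
\[
W(x,s)=U(x,s)-\widetilde U(x^*,s),\qquad x\cdot\nu\ge a,\quad0\le s\le t.
\]
It vanishes at $s=0$ and, by \eqref{up}, on the plane. Where $W>0$, we have $U(x,s)>0$ and $\widetilde U(x^*,s)<v_*s$, so $\widetilde U=U$ near $(x^*,s)$. There $W_s-\Delta W\le-E_0(x^*)\le0$. Hence $W\le0$.

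It follows that $U(t)$ is nonincreasing in the direction $\nu$ on $\{x\cdot\nu\ge r(t)\}$. In particular, it is radially nonincreasing for $|x|\ge r(t)$. If $|x|\ge2r(t)$, every direction within the angle $\pi/3$ of $x$ is allowed, so
\begin{equation}\label{cone}
U(\cdot,t)\le U(x,t)\quad\text{in }B_{\varrho/4}\Big(x+\frac\varrho2\frac x{|x|}\Big),\quad\text{for all }\varrho>0.
\end{equation}
Together with \eqref{low}, this proves (iii). It also shows that $G(t)$ has a radial function $\rho(\cdot,t)>2r(t)$. This function is lower semicontinuous because $G(t)$ is open, and upper semicontinuous by \eqref{cone}.

For (ii), by \eqref{low} we may assume that $x\in G(t)$ and $|x|\ge2r(t)$. Take $\varrho=\min\{1,\dist(x,G(t)^c)\}$. Then $U(t)$ is positive at the center of the ball in \eqref{cone}. So (O3), \eqref{Ut} and \eqref{cone} give $U(x,t)\ge\kappa\varrho^2/16$.

\smallskip
{\sc 3. The speed of the interface.} Let $\theta=c_1/M\le1$ and $\lambda>1$. In the region $t\ge t_1$, $|x|\ge r(t)$, consider
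\[
U^\lambda(x,t)=\lambda^{-2}U\big(\lambda x,\,t_1+\lambda^{2\theta}(t-t_1)\big).
\]
It is a subsolution, because $\lambda^{2\theta-2}U_t-\Delta U\le U_t-\Delta U$. At $t=t_1$, radial monotonicity gives $U^\lambda\le U$. On $|x|=r(t)$, radial monotonicity, \eqref{Ut}, \eqref{low} and $\lambda^{2\theta}-1\le\theta(\lambda^2-1)$ give
\[
U^\lambda\le\lambda^{-2}\big(U+M(\lambda^{2\theta}-1)t\big)\le\lambda^{-2}\big(U+(\lambda^2-1)c_1t\big)\le U.
\]
By (O1), $U^\lambda\le U$ in the whole region. Therefore
\[
\rho(\nu,t)\le\rho\big(\nu,t_1+\lambda^{2\theta}(t-t_1)\big)\le\lambda\rho(\nu,t).
\]
So $\rho$ is jointly continuous and $0\le\partial_t\log\rho\le1/(2\theta(t-t_1))$. This completes the proof of (i).\qed

\end{appendices}

\end{document}
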